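\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QZ}{\QQ_\ell/\ZZ_\ell}
\newcommand{\sM}{\mathscr M}
\newcommand{\sMb}{\overline{\mathscr M}}
\newcommand{\Mb}{\overline M}
\newcommand{\sX}{\mathscr X}
\newcommand{\sfS}{\mathsf S}
\newcommand{\sfW}{\mathsf W}
\newcommand{\rH}{\mathrm H}
\newcommand{\M}{\mathrm M}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\KH}{\operatorname{KH}}
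\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title[Cohomological invariants of $\sM_{g,n}$]{Cohomological invariants of $\sM_{g,n}$ via graphs and cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all pairs $(g,n)$ for which the cohomological invariants of the moduli stack $\sM_{g,n}$ of complex curves have a basis modulo large primes. If $g=0$ or $3g+2n\le 24$, a basis is given by weight systems on graphs. In every other case, and in particular for $\sM_g$ with $g\ge 9$, cusp forms produce non-constant invariants modulo every prime, and there is no basis modulo any prime.

Using Heegner cycles, we also prove that $\sM_{10}$ has infinitely many cohomological invariants with coefficients in $\ZZ/\ell$, for every prime $\ell$.
\end{abstract}
\maketitle

\section*{Introduction}
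A cohomological invariant of a moduli stack attaches a Galois cohomology class, or more generally an element of a cycle module, to every object defined over a field \cite{GMS,Pir}. Di Lorenzo \cite{DL} asks what the invariants of $\sM_{g,n}$ are and whether some structure governs them. He proves that those of $\sM_{3,n}$ contain the invariants of $\mathrm{Sp}_6(2)$.

The complete answers known for $\sM_{1,1}$, for $\sM_2$ \cite{Pir,DLP} and for Weyl groups all have the same shape. There are invariants $b_i$ with coefficients in $\ZZ/\ell$ such that, for every cycle module $\M$ killed by $\ell$, each invariant with coefficients in $\M$ is uniquely a combination of the $b_i$ with constant coefficients. We call such a family a \emph{basis modulo $\ell$}.

\begin{question}
For which $(g,n)$ does $\sM_{g,n}$ have a basis? Is the group of mod $\ell$ invariants of $\sM_g$ over $\CC$ at least finite?
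\end{question}

We answer the first question for every $(g,n)$, up to finitely many primes. Let $\sfW^r_{g,n}$ be the lattice of \emph{weight systems} of degree $r$. These are the functions on stable graphs with $r$ edges that satisfy the explicit linear relations of \S\ref{sub:weight}.

\begin{thmA}[Theorems \ref{thm:basis} and \ref{thm:nobasis}]
Let the base field be $\CC$.
\begin{enumerate}
\item If $g=0$ or $3g+2n\le24$, then $\sM_{g,n}$ has a basis modulo all but finitely many primes $\ell$. For these primes and every cycle module $\M$ killed by $\ell$,
\[\Inv^\bullet(\sM_{g,n},\M)\simeq\bigoplus_{r}\sfW^r_{g,n}\otimes\M^{\bullet-r}(\CC).\]
\item In all other cases, and for every prime $\ell$, the stack $\sM_{g,n}$ has non-constant mod $\ell$ invariants. It has no basis modulo $\ell$, and not even a generating family.
\end{enumerate}
\end{thmA}

For curves without markings the dividing line is therefore between genus eight and genus nine. The second question has a negative answer.

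\begin{thmB}[Theorem \ref{thm:infinite}]
For every prime $\ell$, the group $\Inv^{27}(\sM_{10},\ZZ/\ell)$ is infinite. More generally, $\Inv^\bullet(\sM_{g,n},\ZZ/\ell)$ is infinite whenever $1\le g\le10$ and $3g+2n\ge25$, except possibly for $(g,n)=(8,1),(8,2),(9,0),(9,1)$.
\end{thmB}

So the ring of mod $\ell$ invariants of $\sM_{10}$ is not finitely generated. Only finitely many of its elements come from \'etale cohomology. In particular, the Galois--Stiefel--Whitney classes of all finite \'etale covers of $\sM_{10}$ together span a subgroup of infinite index.

Two points are left open. We do not determine the exceptional primes in Theorem A(1). We also do not know whether Theorem B extends to all the pairs of Theorem A(2); see Remark \ref{rmk:limit}.

\subsection*{Strategy of proof}
An invariant of $\sM_{g,n}$ has iterated residues along the boundary strata of $\sMb_{g,n}$. When $3g+2n\le24$, an argument with zero-cycles shows that the deepest non-zero residues are constant. They then form a weight system.

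When $3g+2n\ge25$, we construct a cohomology class whose residue along some stratum is a cusp form on a moduli space of curves of genus one. The Hodge--Tate map shows that it gives non-zero invariants at every prime, and its weight rules out a generating family.

For Theorem B, Heegner cycles give infinitely many invariants of $\sMb_{1,11}$. We lift them to $\sM_{10}$ by computing the obstructions in Kato homology.

\subsection*{Relation with other works}
Jaramillo Puentes and Pirisi \cite{JPP} construct non-trivial mod $2$ invariants of $\sM_g$ in every genus over totally real fields.

The bound $3g+2n\le24$ is the one found by Canning, Larson, Payne and Willwacher \cite{CLPW1} for the rational cohomology of $\sM_{g,n}$ to be of Tate type. Non-Tate cohomology alone does not give invariants: we need classes represented by logarithmic forms, and the odd weight classes on $\sM_9$ found in \cite{PW,CLPW2} are not of this kind. The link between graphs and the cohomology of $\sM_{g,n}$ that we use is that of Chan, Galatius and Payne \cite{CGP1,CGP2}. Graphs with one vertex decorated by a cusp form are due to Payne and Willwacher \cite{PW}. The classes of \S\ref{sub:trivalent} are modelled on theirs, and cases such as $(7,2)$, $(8,1)$ and $(11,0)$ already appear, in dual form, in \cite{PW,CLPW2}.

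The use of Galois actions and $\ell$-adic Hodge theory to detect cycles modulo $\ell$ goes back to Bloch and Esnault \cite{BE}. Schoen \cite{Sch2} and Totaro \cite{Tot} used it to produce infinite Chow groups modulo $\ell$. Heegner cycles were shown to generate groups of infinite rank in \cite{Sch1,Bur,Lil}. Like Burungale \cite{Bur}, we detect them with the formula of Bertolini, Darmon and Prasanna \cite{BDP}.

\subsection*{Structure of the paper}
Section \ref{sec:coh} collects general facts on invariants. Sections \ref{sec:graphs} and \ref{sec:cusp} prove the two parts of Theorem A, and Section \ref{sec:ten} proves Theorem B.

\subsection*{Notation and assumptions}
We work over $\CC$ and assume $2g-2+n>0$. We set $N=3g-3+n$. Cycle modules are those of Rost \cite{Ros}. Tate twists are omitted unless a Galois action matters. Whenever convenient we identify $\CC$ with $\overline\QQ_\ell$.

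Coarse spaces are denoted $M_{g,n}$ and $\Mb_{g,n}$. The latter is the quotient of a smooth projective variety by a finite group \cite{BP}. After inverting the order of that group, correspondences act on its Chow groups with coefficients as they do for a smooth variety.

\section{Cohomological invariants}\label{sec:coh}
\subsection{Basic definitions}
Let $\sX$ be a smooth connected quotient stack. Choose a smooth variety $U$ which is open in a vector bundle over $\sX$, with complement of large codimension. For a cycle module $\M$ we have
\[\Inv^\bullet(\sX,\M)=A^0(U,\M),\]
the group of elements of $\M^\bullet(\CC(U))$ that are unramified along all divisors of $U$ \cite{Pir,DLP}. In particular, restriction to a dense open substack is injective.

We write $\Inv^d(\sX,D)$ when $\M$ is Galois cohomology with coefficients in $D$. By the norm residue theorem \cite{Voe}, the ring $\Inv^\bullet(\sX,\ZZ/\ell)$ acts on $\Inv^\bullet(\sX,\M)$ whenever $\ell\M=0$, and
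\begin{equation}\label{eq:BK}
\Inv^d(\sX,\ZZ/\ell^m)=\Inv^d(\sX,\QZ)[\ell^m].
\end{equation}

\begin{df}
A family of homogeneous elements $b_i\in\Inv^\bullet(\sX,\ZZ/\ell)$ is a \emph{generating family} (respectively a \emph{basis}) \emph{modulo $\ell$} if the map
\[\bigoplus_i\M^\bullet(\CC)\longrightarrow\Inv^\bullet(\sX,\M),\qquad(\mu_i)\longmapsto\sum b_i\mu_i\]
is surjective (respectively bijective) for every cycle module $\M$ killed by $\ell$.
\end{df}

\subsection{Relation with cohomology}
Set $\Inv^d(\sX,\QQ_\ell)=\QQ\otimes\varprojlim_m\Inv^d(\sX,\ZZ/\ell^m)$. By \eqref{eq:BK} this is the rational Tate module of $\Inv^d(\sX,\QZ)$. Cohomology classes define invariants, so there is a map
\[\rho\colon\rH^d(\sX,\QQ_\ell)\longrightarrow\Inv^d(\sX,\QQ_\ell).\]
The next lemma is a variant, valid at every prime, of results in \cite{BE,FKW}. We claim no originality for it.

\begin{lm}\label{lm:HT}
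Let $X$ be a smooth projective variety over $\overline\QQ_\ell$. The kernel of $\rho$ is contained in the kernel of the Hodge--Tate map $\mathrm{HT}\colon\rH^d(X,\QQ_\ell)\to\rH^0(X_{\CC_\ell},\Omega^d)$.
\end{lm}
\begin{proof}
Let $u\in\rH^d(X,\ZZ_\ell)$ vanish at the generic point modulo every power of $\ell$. Choose an affinoid open subset $\mathbb T\simeq\operatorname{Spa}\CC_\ell\langle T_1^{\pm1},\dots,T_e^{\pm1}\rangle$ of $X_{\CC_\ell}^{\rm an}$. For each $m$, the class $u$ vanishes modulo $\ell^m$ on a dense Zariski open set. This set contains $\mathbb T_m=\{|\phi_m|=1\}$ for some function $\phi_m$ on $\mathbb T$ of Gauss norm one. Hence the image of $u$ in $\rH^d_{\text{pro\'et}}(\mathbb T_m,\widehat{\mathcal O}^+)$ is divisible by $\ell^m$.

The products of the Kummer classes of the $T_i$ generate this $\mathcal O^+(\mathbb T_m)$-module up to a cokernel killed by $\ell^c$, with $c$ independent of $m$. Their Hodge--Tate images are the products of the forms $d\log T_i$ \cite[\S8]{BMS}. So the coefficients of $\mathrm{HT}(u)$ in this basis have Gauss norm at most $|\ell|^{m-c}$ for all $m$, and they vanish.
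\end{proof}

Let $W_\bullet$ denote the weight filtration.

\begin{prop}\label{prop:obstruction}
Suppose that $\rho(u)\ne0$ for some $u\in W_{2d-1}\rH^d(\sX,\QQ)$. Then $\Inv^d(\sX,\ZZ/\ell)\neq0$, and $\sX$ has no generating family modulo $\ell$.
\end{prop}
\begin{proof}
We may lift $u$ to an integral class after scaling. The invariants $u/\ell^j\in\Inv^d(\sX,\QZ)$ are not all zero. The first non-zero one is an element $\alpha$ of $\Inv^d(\sX,\ZZ/\ell)$, by \eqref{eq:BK}.

By \cite[Theorem 1.3]{Kah}, the functor $\M\mapsto\Inv^0(\sX,\M)$ is corepresented by a cycle module $\mathrm C$ with
\[\mathrm C^{-i}(\CC)=\operatorname{Hom}_{\mathrm{DM}}(\ZZ(i)[i],M(U)),\]
where $M(U)$ is the motive of $U$. Suppose that $(b_i)$ is a generating family. Then the universal invariant with coefficients in $\mathrm C/\ell$ is a finite sum $\sum b_i\mu_i$, with $\mu_i\in\mathrm C^{-d_i}(\CC)$ and $d_i=\deg b_i$. Applying the morphism of cycle modules that classifies $\alpha$, we get
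\[\alpha=\sum b_i\cdot\mu_i^*\alpha,\qquad\mu_i^*\alpha\in\rH^{d-d_i}(\CC,\ZZ/\ell).\]
The terms with $d_i\ne d$ vanish. If $d_i=d$, then $\mu_i^*\alpha=(\mu_i^*u)/\ell^j$. The class $\mu_i^*u$ lies in the Betti realization $\ZZ(-d)$ of $\ZZ(d)[d]$, which is pure of weight $2d$. Thus $\mu_i^*u=0$. We get $\alpha=0$, a contradiction.
\end{proof}

\subsection{Invariants of top degree}\label{sub:kato}
The \emph{Kato complex} $K(X)$ of a variety $X$ is Rost's complex with terms
\[K_a(X)=\bigoplus_{\dim x=a}\rH^a(\CC(x),\QZ).\]
We write $\KH_a(X)$ for its homology. If $X$ is normal, its top homology is the group of classes unramified along all divisors. The following facts come from \cite{Ros}, together with the vanishing of Galois cohomology above the transcendence degree.
\begin{enumerate}
\item[(K1)] The complex is covariant for proper maps, and $K(X)/K(Z)=K(X\smallsetminus Z)$ for $Z$ closed.
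\item[(K2)] We have $\KH_\bullet(X\times\mathbb A^1)=0$. Hence projective bundles, and blow-ups of smooth varieties along smooth centres, induce isomorphisms on $\KH_\bullet$.
\item[(K3)] Let $X$ and $Y$ be smooth and projective over a smooth base $S$. A cycle of dimension $\dim X$ on $X\times_SY$ induces a map $\KH_\bullet(X)\to\KH_\bullet(Y)$, compatibly with composition and rational equivalence. This map is zero if the cycle does not dominate $X$.
\end{enumerate}
For the last assertion, note that $\KH_\bullet(X)$ is the Zariski cohomology of the sheaf $\mathcal H^{\dim X}(\QZ)$. The map factors through the pullback to a smooth variety of smaller dimension, on which that sheaf is zero.

\begin{df}
An $\ell$-primary torsion group $A$ is \emph{small} if $(\ell^mA)[\ell]$ is finite for some $m$.
\end{df}

Small groups form a Serre subcategory. We always regard Kato complexes in the quotient category $\mathcal Q$, which is $\QQ$-linear. In $\mathcal Q$ the Kato homology of a point is zero, and $K(X/G)=K(X)_G$ for a finite group $G$. If $A\neq0$ in $\mathcal Q$, then $A[\ell]$ is infinite.

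\section{Stable graphs}\label{sec:graphs}
\subsection{Residues}
By a \emph{graph} we mean a stable graph of type $(g,n)$ with an ordering of its edges. Legs count as half-edges but not as edges. We set $\sMb_\Gamma=\prod_v\sMb_{g(v),n(v)}$, with interior $\sM_\Gamma$. A family $(x_\Gamma)$ is \emph{alternating} if it is compatible with isomorphisms of graphs and if reordering the edges multiplies it by the sign of the permutation.

A boundary divisor $D$ of $\sMb_\Gamma$ determines a graph $\Gamma_D$ with one more edge, which we place first. We write $D_*$ for the Gysin map from the normalization of $D$.

The boundary of $\sMb_{g,n}$ has normal crossings. So an invariant or a cohomology class $\alpha$ of $\sM_{g,n}$ has iterated residues $\partial_\Gamma\alpha$ on the stacks $\sM_\Gamma$. They form an alternating family, and the residue of $\partial_\Gamma\alpha$ along $D$ pulls back to $\partial_{\Gamma_D}\alpha$. Residues commute with $\rho$. The degeneration of Deligne's weight spectral sequence \cite{Del} gives the following.

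\begin{lm}\label{lm:deligne}
Let $x_\Gamma\in\rH^q(\sMb_\Gamma,\QQ)$ be an alternating family indexed by the graphs with $r$ edges. Suppose that for every graph $\Gamma$ with $r-1$ edges we have
\begin{equation}\label{eq:gysin}
\sum_DD_*\,x_{\Gamma_D}=0\quad\text{in }\rH^{q+2}(\sMb_\Gamma,\QQ).
\end{equation}
Then there is a class $u\in W_{q+2r}\rH^{q+r}(\sM_{g,n},\QQ)$ with $\partial_\Gamma u=x_\Gamma|_{\sM_\Gamma}$ for all graphs with $r$ edges.
\end{lm}

\subsection{Inert vertices}
Let $v$ be a vertex of genus $h$ with $s$ loops and $p$ other half-edges, so that its valence is $m=p+2s$. The group $B_v=(\ZZ/2)^s\rtimes S_s$ flips and permutes the loops. Let $e_v\in\QQ[B_v]$ be the idempotent attached to the sign character of $S_s$.

\begin{df}
The vertex $v$ is \emph{inert} if $e_v$ kills the classes of degree zero in $\CH_0(\Mb_{h,m})_\QQ$.
\end{df}

We use the known unirationality of $M_{h,m}$ in the following cases: $h=0$; $h=1$ and $m\le10$; $h=2$ and $m\le12$; $h\ge3$ and $2h+m\le20$. See \cite{Bel,CF,Log} and \cite[Table 1]{KT}.

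\begin{lm}\label{lm:low genus}
The vertex $v$ is inert if $h=1$ and $p+s\le10$, or if $h=2$ and $p+s+\min(s,1)\le12$.
\end{lm}
\begin{proof}
The group $\CH_0(\Mb_{h,m})_\QQ$ is generated by smooth pointed curves. For a smooth curve $C$, the Fulton--MacPherson space of $m$ points on $C$ is birational to $C^m$ and maps to $\Mb_{h,m}$. This gives an equivariant map $\CH_0(C^m)_\QQ\to\CH_0(\Mb_{h,m})_\QQ$.

Let $h=1$. Then $\Sym^2C$ is a $\PP^1$-bundle over $C$. After applying $e_v$, we may therefore replace the ends $(x,y)$ of each loop by $(w,w)$, where $2w=x+y$. The resulting points lie on a fixed stratum $\Mb_{1,p+s}$, which is unirational.

Let $h=2$, and let $o$ be a Weierstrass point. Write each end $x$ of a loop as $([x]-[o])+[o]$ and expand the product. We claim that $e_v$ kills every term in which all four ends of two loops have degree zero.

Indeed, $e_v$ is a multiple of the analogous idempotent $e\in\QQ[S_4]$ for these two loops. The module $\QQ[S_4]e$ is the standard representation, which has a vector fixed by $S_3$. So $e$ lies in the two-sided ideal generated by the symmetrizer of $S_3$. This symmetrizer kills every product of three cycles of degree zero. To see this, note that $\Sym^3C$ is a $\PP^1$-bundle over the Jacobian, and that on an abelian surface the Pontryagin product of three such cycles vanishes \cite{Blo}. This proves the claim.

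The remaining terms are combinations of points with at most $12$ coordinates different from $o$. Let $z$ be one of those coordinates, or any point if there is none. Replace $[o]$ by $\frac12([z]+[\iota z])$, where $\iota$ is the hyperelliptic involution. Each point now belongs to a family obtained from $j\le12$ varying points on a varying curve, by repeating points and applying $\iota$. Inserting fixed rational tails where points coincide, such a family gives a rational map $M_{2,j}\dashrightarrow\Mb_{2,m}$. The closure of its image is unirational, so all members of the family have the same class. All these families contain $(C;o,\dots,o)$, and the lemma follows.
\end{proof}

\begin{cor}\label{cor:inert}
If $3g+2n\le30$, every vertex of genus $h\neq1$ is inert. If $g=0$ or $3g+2n\le24$, every vertex is inert.
\end{cor}
\begin{proof}
Remove $v$ together with its loops and legs. Suppose that a component $c$ of what remains has genus $g_c$, has $n_c$ legs, and is joined to $v$ by $p_c$ edges. Then $g=h+s+\sum_c(g_c+p_c-1)$. Stability gives $3(g_c+p_c-1)+2n_c\ge2p_c$. Summing over $c$ and adding the legs at $v$, we obtain
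\[2p+3s\le3(g-h)+2n.\]
If $3g+2n\le30$ and $h=2$, this gives $2p+3s\le24$. If $3g+2n\le24$ and $h=1$, it gives $2p+3s\le21$. Lemma \ref{lm:low genus} applies in both cases. For $h\ge3$ we have $2h+m\le2g+n\le20$, so $M_{h,m}$ is unirational, as it is for $h=0$.
\end{proof}

\begin{lm}\label{lm:constant}
Suppose that all vertices of $\Gamma$ are inert, and set $e=\prod_ve_v$.
\begin{enumerate}
\item For all but finitely many $\ell$, and every $\M$ killed by $\ell$, the elements of $\Inv^\bullet(\sMb_\Gamma,\M)$ fixed by $e$ are constant.
\item For every $\ell$, we have $e\cdot\KH_\bullet(\Mb_\Gamma)=0$ in $\mathcal Q$.
\end{enumerate}
\end{lm}
\begin{proof}
The correspondence $e$ sends all points of $\Mb_\Gamma$ to the same class $z$. By \cite{BS}, it is rationally equivalent to the sum of $\Mb_\Gamma\times z$ and a cycle that does not dominate the first factor. This equivalence involves only finitely many denominators. For (1), evaluate an invariant on the restriction of these cycles to the generic point of the first factor. For (2), use (K3).
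\end{proof}

\subsection{Weight systems}\label{sub:weight}
\begin{df}
A \emph{weight system} of degree $r$ is an alternating integer-valued function $w$ on graphs with $r$ edges that satisfies \eqref{eq:gysin} with $q=0$. We write $\sfW^r_{g,n}$ for the lattice of weight systems.
\end{df}

This condition is combinatorial. In positive genus the boundary divisors are linearly independent \cite{AC}, and in genus zero the one-dimensional strata span $\rH_2$ \cite{Kee}. So for $r>0$ it amounts to the following two requirements.
\begin{enumerate}
\item[(i)] The function $w$ vanishes on graphs with a loop or a vertex of positive genus.
\item[(ii)] Take a rational vertex of a graph with $r-1$ edges, and partition its half-edges into four non-empty sets $A,B,C,D$. Then
\[w_{A\cup B}+w_{A\cup C}+w_{A\cup D}=w_A+w_B+w_C+w_D.\]
Here $w_S$ is the value on the graph where a new edge splits off $S$, and $w_S=0$ if $|S|=1$.
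\end{enumerate}
In the top degree $r=N$, condition (ii) is the \emph{IHX relation}: the values on the three resolutions of a four-valent vertex add up to zero.

\begin{thm}\label{thm:basis}
Assume that $g=0$ or $3g+2n\le24$. For all but finitely many primes $\ell$, the stack $\sM_{g,n}$ has a basis modulo $\ell$ whose elements of degree $r$ have as residues a basis of $\sfW^r_{g,n}/\ell$.
\end{thm}
\begin{proof}
By Lemma \ref{lm:deligne}, for each $r$ there are classes in $\rH^r(\sM_{g,n},\ZZ)$ whose residues form a basis of $\sfW^r_{g,n}\otimes\QQ$. For large $\ell$ these residues also form a basis of $\sfW^r_{g,n}/\ell$. Let $b_{r,i}$ be the associated mod $\ell$ invariants.

For each graph $\Gamma$, choose finitely many complete curves mapping to $\sMb_\Gamma$ which span $\rH_2(\sMb_\Gamma,\QQ)$, meet the interior, and avoid the strata of codimension two. General complete intersections in a smooth finite cover will do. The lattice $\sfW^r_{g,n}$ is cut out by the finitely many integral equations
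\begin{equation}\label{eq:curves}
\sum_D(B\cdot D)\,w(\Gamma_D)=0,
\end{equation}
where $B$ runs over these curves. For large $\ell$, the solutions of \eqref{eq:curves} in any $\ZZ/\ell$-vector space $V$ form the group $\sfW^r_{g,n}\otimes V$.

Let $\alpha\ne0$ be an invariant with coefficients in $\M$. Define its \emph{depth} $r$ as the largest number of edges of a graph $\Gamma$ with $\partial_\Gamma\alpha\ne0$. If $\Gamma$ has $r$ edges, then $\partial_\Gamma\alpha$ has no residues, so it extends to $\sMb_\Gamma$. It is fixed by $e$, because residues are alternating. By Corollary \ref{cor:inert} and Lemma \ref{lm:constant}, it is a constant $w(\Gamma)\in\M^\bullet(\CC)$.

If $\Gamma$ has $r-1$ edges, the reciprocity law for the restriction of $\partial_\Gamma\alpha$ to a curve $B$ is exactly \eqref{eq:curves}. So $w\in\sfW^r_{g,n}\otimes\M^\bullet(\CC)$. For degree reasons, an invariant $b_{r,i}\mu$ with $\mu$ constant has depth at most $r$. Hence there are unique constants $\mu_i$ such that $\alpha-\sum_ib_{r,i}\mu_i$ is zero or has smaller depth. By induction the $b_{r,i}$ generate. Applying the same uniqueness to the largest $r$ that occurs in a relation shows that they are independent.
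\end{proof}

\section{Cusp forms}\label{sec:cusp}
This section proves the second half of Theorem A.

\begin{thm}\label{thm:nobasis}
Assume that $g\ge1$ and $3g+2n\ge25$. For every prime $\ell$, the stack $\sM_{g,n}$ has a non-zero mod $\ell$ invariant of positive degree, and it has no generating family modulo $\ell$.
\end{thm}

\subsection{Curves of genus one}
Let $\sfS_{p+1}\subset\rH^p(\sMb_{1,p},\QQ)$ be the Hodge substructure of type $(p,0)+(0,p)$. By Eichler--Shimura theory, it is the realization of the motive of cusp forms of level one and weight $p+1$. It is non-zero exactly when $p$ is odd, $p\ge11$ and $p\ne13$. The group $S_p$ acts on it by the sign, and $\sfS_{12}=\rH^{11}(\sMb_{1,11},\QQ)$.

For $\omega\in\sfS_{p+1}$, write $\omega(h_1,\dots,h_p)$ for its pullback along the map $\sMb_{1,m}\to\sMb_{1,p}$ that remembers the markings $h_1,\dots,h_p$. These pullbacks span the part of $\rH^p(\sMb_{1,m})$ of type $(p,0)+(0,p)$. This follows from the Leray spectral sequence for the powers of the universal elliptic curve; see \cite{CLP,CLPW2} for $p=11,15$.

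\begin{lm}\label{lm:cusp survives}
If $\sfS_{p+1}\ne0$, then $\rho$ is non-zero on $\sfS_{p+1}$, for every prime $\ell$.
\end{lm}
\begin{proof}
The Galois representation $\sfS_{p+1}\otimes\QQ_\ell$ has Hodge--Tate weights $0$ and $p$. Apply Lemma \ref{lm:HT} to a resolution of $\Mb_{1,p}$.
\end{proof}

Let $D_{ij}\simeq\sMb_{1,p}$ be the divisor of $\sMb_{1,p+1}$ where the markings $i$ and $j$ collide. Let $\pi_i$ be the map that forgets $i$.

\begin{lm}\label{lm:criterion}
Let $\omega_{ij}\in\sfS_{p+1}$ be classes on the divisors $D_{ij}$. Suppose that $\sum_{j\ne i}\omega_{ij}=0$ for each $i$, where $D_{ij}$ is identified with $\sMb_{1,p}$ by $\pi_i$. Then $\sum_{i<j}(D_{ij})_*\omega_{ij}=0$.
\end{lm}
\begin{proof}
The sum has type $(p+1,1)+(1,p+1)$. By Poincar\'e duality it suffices to pair it with the classes $\pi_i^*\eta$, for $\eta\in\sfS_{p+1}$. Such a class vanishes on $D_{jk}$ if $i\notin\{j,k\}$, because $\pi_i(D_{jk})$ has dimension $p-1$. The remaining terms cancel by hypothesis.
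\end{proof}

In the next lemma $*$ denotes the node of a separating boundary divisor, and $z$ denotes the list of remaining markings. The second relation is, in dual form, part of the computations in \cite{CLPW1,CLPW2}.

\begin{lm}\label{lm:relations}
Let $\omega\in\sfS_{12}$.
\begin{enumerate}
\item Let $P$ and $Q$ be disjoint pairs of markings of $\sMb_{1,12}$, and let a prime denote the other element of a pair. Then
\[\sum_{a\in P,\ b\in Q}(D_{ab})_*\,\omega(*,a',b',z)=0.\]
\item In $\sMb_{2,10}$, let $D_{\rm irr}$ be the divisor of curves with a non-separating node, with branches $x,y$. Let $D_\emptyset$ be the divisor of curves with an unmarked elliptic tail. Then
\[(D_{\rm irr})_*\big(\omega(x,z)+\omega(y,z)\big)+24\,(D_\emptyset)_*\,\omega(*,z)=0.\]
\end{enumerate}
\end{lm}
\begin{proof}
For (1), forgetting $a\in P$ gives $\omega(b,a',b',z)+\omega(b',a',b,z)=0$. The same holds for the elements of $Q$, so Lemma \ref{lm:criterion} applies.

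For (2), attach a general pencil of plane cubics at $*$. This gives a map $\sM_{1,11}\times\PP^1\to\sMb_{2,10}$. Pullback followed by integration over $\PP^1$ defines
\[t\colon\rH^{13}(\sMb_{2,10},\QQ)\longrightarrow\rH^{11}(\sM_{1,11},\QQ).\]
The pencil has twelve nodal members, so $t$ sends the first summand to $24\omega$. The normal bundle of $D_\emptyset$ has degree $-1$ on the pencil, so $t$ sends $(D_\emptyset)_*\omega(*,z)$ to $-\omega$. In particular $t$ has rank at least two. The group $\rH^{13}(\sMb_{2,10},\QQ)\simeq\sfS_{12}(-1)$ has dimension two \cite[Theorem 1.7]{CLPW1}. Hence $t$ is injective, and the relation follows.
\end{proof}

\subsection{Stars}
A \emph{rooted graph} is a graph with a distinguished vertex, and a contraction of a rooted graph is again rooted. So \eqref{eq:gysin} makes sense for families indexed by rooted graphs. Summing such a solution over the choices of root gives a solution of the unrooted equations. A \emph{tripod} is a rational trivalent vertex joined to the root by three edges.

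Let $n\le11$ and $r=11-n$. A \emph{star} is a rooted graph with $r$ edges such that:
\begin{itemize}
\item the root has genus one, carries all the legs, and meets every edge;
\item every other vertex has genus zero or one.
\end{itemize}
Let $c(\Gamma)$ be the product over the non-root vertices of the following factors: $24$ for a vertex of genus one, and $\binom{m-1}2$ for a rational vertex of valence $m$. Fix $\omega\in\sfS_{12}$. For a star $\Gamma$ we set
\[x_\Gamma=c(\Gamma)\sum\omega(h_1,\dots,h_r,1,\dots,n).\]
The sum is over all choices of an end $h_i$ of the $i$-th edge at the root, so each loop contributes two choices. We set $x_\Gamma=0$ for all other rooted graphs. This family is alternating.

\begin{prop}\label{prop:stars}
The family $(x_\Gamma)$ satisfies \eqref{eq:gysin}.
\end{prop}
\begin{proof}
It suffices to consider a rooted graph $\Gamma$ obtained from a star by contracting one edge. Its root $v$ has genus one or two, carries all the legs, and meets every edge.

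Call a set $S$ of half-edges at $v$ \emph{admissible} if its elements lie on loops, no two on the same loop. Let $D_S$ be the divisor where $S$ splits off onto a component of genus $g(v)-1$, the other component being the new root. The divisors $D$ for which $\Gamma_D$ is a star are the $D_S$ with $S$ admissible, together with $D_{\rm irr}$ when $g(v)=2$.

Suppose that $g(v)=1$. Choose two loops, and choose an end at $v$ of each of the other $r-3$ edges. Together with the legs, these give $4+(r-3)+n=12$ markings. Pull back the relation of Lemma \ref{lm:relations}(1) along the map that remembers these markings, listing the arguments of $\omega$ after $*$ in the order of the edges. The preimage of $D_{ab}$ is the sum of the $D_S$ for which $S\smallsetminus\{a,b\}$ consists of forgotten half-edges and $a,b\in S$.

Now sum over all the choices. An admissible set $S$ occurs for each choice of a pair $\{a,b\}\subset S$. On the other loops that meet $S$ the remembered end is forced, and on the loops that do not meet $S$ it is arbitrary. The new vertex has valence $|S|+1$, so its factor is $\binom{|S|}2$, the number of pairs. Multiplying the sum by $c(\Gamma)$ therefore gives \eqref{eq:gysin}.

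Suppose that $g(v)=2$. Choose an end at $v$ of each of the $r-1$ edges. Together with the legs, these give ten markings. Pull back the relation of Lemma \ref{lm:relations}(2) along the map that remembers them. The preimage of $D_{\rm irr}$ is $D_{\rm irr}$. The preimage of $D_\emptyset$ is the sum of the $D_S$ over all sets $S$ of forgotten half-edges. Summing over the choices and multiplying by $c(\Gamma)$ again gives \eqref{eq:gysin}.
\end{proof}

\subsection{Trivalent graphs}\label{sub:trivalent}
A \emph{block} of type $(h,q)$ is a non-zero weight system of top degree for $\sM_{h,q}$ which is invariant under $S_q$. We use four blocks.
\begin{itemize}
\item The constant $1$ is a block of type $(0,3)$.
\item There are blocks of types $(2,2)$ and $(5,2)$. Indeed, the top weight parts of $\rH^6(\sM_3,\QQ)$ and $\rH^{15}(\sM_6,\QQ)$ are non-zero \cite{CGP1}, so $\sfW^6_{3,0}$ and $\sfW^{15}_{6,0}$ are non-zero. Evaluate a non-zero element on the graph obtained by joining the two legs. The result is symmetric. It is non-zero because every graph in the support has a non-separating edge.
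\item There is a block of type $(1,9)$. By \cite[Theorem 1.2]{CGP2}, the representation $\sfW^9_{1,9}\otimes\QQ$ is induced from the sign of the action of the dihedral group on the edges of a $9$-gon. This character is trivial.
\end{itemize}

Take blocks $w_1,\dots,w_b$ of types $(h_i,q_i)$, where only the tripod type $(0,3)$ may be repeated. Set
\[g=1+\sum_i(h_i+q_i-1),\qquad p=n+\sum_iq_i.\]
Consider graphs with a root of genus one and valence $p$ that carries all the legs, and whose other vertices are rational and trivalent. They have $N-p$ edges. We define a function $w$ on these graphs, alternating both in the edges and in the half-edges at the root.

Suppose that removing the root and the legs leaves components $C_1,\dots,C_b$ of types $(h_i,q_i)$. Order the half-edges at the root with the legs last. List first the edges at the root, in the same order, and then the edges of $C_1,\dots,C_b$. We set $w(\Gamma)=\prod_iw_i(C_i)$. On all other graphs we set $w=0$. This is well defined, because the blocks are symmetric and tripods have no internal edges. The function $w$ is non-zero, vanishes on graphs with a loop, and satisfies the IHX relation away from the root.

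\begin{prop}\label{prop:trivalent}
For $\omega\in\sfS_{p+1}$, the family $x_\Gamma=w(\Gamma)\,\omega$ satisfies \eqref{eq:gysin}.
\end{prop}
\begin{proof}
The equations obtained by contracting an edge away from the root are the IHX relations. It remains to consider a graph $\Gamma$ whose root has genus one and valence $p+1$, and whose other vertices are rational and trivalent. We check the hypothesis of Lemma \ref{lm:criterion} for a half-edge $i$ at the root. If $i$ is a leg, all terms vanish. So assume that $i$ lies on an edge $\{i,i'\}$.

For any half-edge $j\ne i$ of $\Gamma$, insert a new vertex between $j$ and its vertex, and move $i$ to this new vertex. Place the new edge first, and let $y_j$ be the value of $w$ on the resulting graph. We have to show that the sum of the $y_j$ over the half-edges at the root is zero.

We have $y_j=0$ if $j$ is a leg, and also if $j=i'$, since then the graph has a loop. For any other edge $\{j,j'\}$, the two graphs differ by a transposition of edges, so $y_j+y_{j'}=0$. Thus the sum of all the $y_j$ is zero. By IHX, the three terms at each trivalent vertex add up to zero. Hence so do the terms at the root.
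\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nobasis}]
We verify the hypothesis of Proposition \ref{prop:obstruction}. By a transfer argument, pullback along $\sM_{g,n+1}\to\sM_{g,n}$ is injective on $\Inv^\bullet(-,\QQ_\ell)$. So we may take the smallest $n$ with $3g+2n\ge25$.

Suppose first that $g\le12$. Then $a=12-g-n$ satisfies $0\le3a\le r=11-n$. Choose $\omega\in\sfS_{12}$ with $\rho(\omega)\ne0$, by Lemma \ref{lm:cusp survives}. Proposition \ref{prop:stars} and Lemma \ref{lm:deligne} give a class $u\in W_{11+2r}\rH^{11+r}(\sM_{g,n},\QQ)$.

The star $\Gamma_0$ with $a$ tripods and $r-3a$ loops has genus $g$, and it has only one vertex of genus one. Hence $\partial_{\Gamma_0}\rho(u)=\rho(x_{\Gamma_0})$. Restrict $x_{\Gamma_0}$ to the stratum $\sMb_{1,11}\subset\sMb_{\Gamma_0}$ where the two ends of each loop collide. We obtain $2^{r-3a}\omega$. Therefore $\rho(x_{\Gamma_0})\ne0$, and so $\rho(u)\ne0$.

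Suppose now that $g\ge13$ and $n=0$. Apply Proposition \ref{prop:trivalent} with $a$ tripods and the further blocks listed below.
\[
\begin{array}{c|c|c|c}
g&a&\text{further blocks}&p\\\hline
2a+7&\text{odd},\ \ge3&(5,2)&3a+2\\
2a+4&\text{odd},\ \ge3&(2,2)&3a+2\\
2a+1&\text{odd},\ \ge5&\text{none}&3a\\
2a+10&\text{odd},\ \ge5&(2,2),\ (5,2)&3a+4\\
16&0&(5,2),\ (1,9)&11
\end{array}
\]
The table covers every $g\ge10$ other than $12$, and $\sfS_{p+1}\ne0$ in each case. Choose $\omega$ with $\rho(\omega)\neq0$. Lemma \ref{lm:deligne} gives a class $u\in W_{2N-p}\rH^N(\sM_g,\QQ)$, one of whose residues is a non-zero multiple of $\omega$. Again $\rho(u)\ne0$.
\end{proof}

\begin{rmk}
The proof shows that, for every prime $\ell$, we have $\Inv^{22}(\sM_g,\ZZ/\ell)\ne0$ for $9\le g\le12$, and $\Inv^{3g-3}(\sM_g,\ZZ/\ell)\ne0$ for every $g\ge10$ other than $12$.
\end{rmk}

\section{Moduli of curves of genus ten}\label{sec:ten}
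\begin{thm}\label{thm:infinite}
Let $\ell$ be any prime. The group $\Inv^{3g-3+n}(\sM_{g,n'},\ZZ/\ell)$ is infinite whenever $n'\ge n$ and $(g,n)$ is one of
\[(1,11),\ (2,10),\ (3,8),\ (4,7),\ (5,5),\ (6,4),\ (7,2),\ (8,3),\ (9,2),\ (10,0).\]
\end{thm}

We first treat genus one, and then lift the resulting invariants along the graphs of \S\ref{sub:trivalent}.

\subsection{Heegner cycles}
Let $X$ be a resolution of $\Mb_{1,11}$ defined over $\QQ$.

\begin{prop}\label{prop:heegner}
The vector space $\Inv^{11}(X,\QQ_\ell)$ has infinite dimension. In particular, $\Inv^{11}(X,\QZ)$ is not small.
\end{prop}

Choose $\nu\in\{5,7\}$ different from $\ell$. Let $Y$ be the Kuga--Sato variety of dimension $11$ over $X_1(\nu)$. There is a generically finite dominant rational map $Y\dashrightarrow X$. The cusp form $\Delta=\sum\tau(m)q^m$ defines a holomorphic $11$-form $\omega_\Delta$ on $X$, and hence on $Y$.

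Let $z$ be a homologically trivial cycle of codimension $6$ on $Y$, defined over a finite unramified extension $F$ of $\QQ_\ell$. Its \'etale Abel--Jacobi class lies in $\rH^1_f(F,\rH^{11}(Y,\QQ_\ell(6)))$. Pairing the Bloch--Kato logarithm of this class with $\omega_\Delta$ gives a number $\lambda(z)\in F$.

\begin{lm}\label{lm:BDP}
The numbers $\lambda(z)$ span a $\QQ_\ell$-subspace of $\overline\QQ_\ell$ of infinite dimension.
\end{lm}
\begin{proof}
Let $K$ be an imaginary quadratic field of odd discriminant in which $\ell$ and $\nu$ split, so that $K\subset\QQ_\ell$. Let $(A,t)\in X_1(\nu)$ be a Heegner point with complex multiplication by $\mathcal O_K$. Let $\omega_A,\eta_A$ be a symplectic basis of $\rH^1_{\rm dR}(A)$ consisting of eigenvectors for $K$, with $\omega_A$ holomorphic. We use two results of \cite[\S\S3.7--3.8]{BDP} on the weight zero component $G_5$ of the Coleman primitive of $\Delta$.
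\begin{enumerate}
\item The $\ell$-adic Abel--Jacobi image of the generalized Heegner cycle on $Y\times A^{10}$ attached to the identity of $A$ takes the value $G_5(A,t)$ on $\omega_\Delta\wedge\omega_A^5\eta_A^5$ \cite[Lemma 3.22]{BDP}.
\item On the ordinary locus, the $\ell$-depletion $G_5^\flat$ equals $5!\,\Phi$, where $\Phi$ is the $\ell$-adic modular function with expansion $\sum_{\ell\nmid m}\tau(m)m^{-6}q^m$ \cite[Proposition 3.24]{BDP}. The value $G_5^\flat(A,t)$ is a rational combination of values of $G_5$ at three Heegner points for $\mathcal O_K$.
\end{enumerate}
The class $\omega_A\otimes\eta_A$ is a $K$-linear combination of divisor classes on $A\times A$. So $\omega_A^5\eta_A^5$ is a $K$-linear combination of classes of algebraic cycles on $A^{10}$. Apply the generalized Heegner cycle to these cycles as a correspondence. By (1), the value $G_5(A,t)$ lies in the span of the $\lambda(z)$. By (2), so does $\Phi(A,t)$.

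If this span had finite dimension, all the values $\Phi(A,t)$ would lie in one finite extension of $\QQ_\ell$. They would then have only finitely many reductions. However, $\Phi=q+\cdots$ has integral coefficients, so it reduces to a non-constant function on the ordinary locus of $X_1(\nu)_{\overline{\mathbb F}_\ell}$. There are infinitely many fields $K$, and their Heegner points reduce to distinct ordinary points, since the reduction of $A$ has endomorphism algebra $K$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:heegner}]
Set $I=\Inv^{11}(X,\QQ_\ell)(6)$ and $V=\sfS_{12}\otimes\QQ_\ell(6)$. The map $\rho\colon V\to I$ is equivariant for $\Aut(\CC)$, and it is non-zero by Lemma \ref{lm:cusp survives}. Since $V$ is an irreducible representation of $\operatorname{Gal}(\overline\QQ/\QQ)$ \cite{Rib}, it is injective.

Let $z$ be a cycle as above, with support $|z|$. Choose a class $\tilde z\in\rH^{11}(Y\smallsetminus|z|,\QQ_\ell(6))$ whose boundary is the class of $z$ in cohomology with supports. Since $|z|$ has codimension at least two, $\rho(\tilde z)$ is an invariant of $Y$. Let $c_z\in I$ be its corestriction to $X$.

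For $\sigma\in\operatorname{Gal}(\overline\QQ_\ell/F)$, the classes $\sigma\tilde z-\tilde z$ form a cocycle that represents the Abel--Jacobi class of $z$. Let $a(z)\in\rH^1_f(F,V)$ be its image under the trace $\rH^{11}(Y)\to\rH^{11}(\Mb_{1,11})$. At the generic point this trace is the corestriction. Hence $\sigma c_z-c_z$ lies in $V\subset I$, and this cocycle represents $a(z)$.

So every linear relation among the $c_z$ holds among the $a(z)$, over a common field of definition. Since $\omega_\Delta$ is pulled back from $\Mb_{1,11}$, the number $\lambda(z)$ depends linearly on $a(z)$. Thus the relation also holds among the $\lambda(z)$. By Lemma \ref{lm:BDP}, the $c_z$ span a space of infinite dimension.
\end{proof}

\subsection{Lifting from the boundary}
From now on we work in the category $\mathcal Q$ of \S\ref{sub:kato}. Let $\mathscr E$ be the universal elliptic curve and let $L_m=\ZZ^m/\ZZ$ be the quotient by the diagonal. Let $P_m$ be the coarse space of $\mathscr E\otimes L_m$. It parametrizes smooth curves of genus one with $m$ points that may coincide. Let $M^{\rm rt}_{1,m}\subset\Mb_{1,m}$ be the locus of curves with rational tails. Contracting the tails gives a proper map $M^{\rm rt}_{1,m}\to P_m$.

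\begin{lm}\label{lm:genus one}
\begin{enumerate}
\item The composition $K(\Mb_{1,m})\to K(M^{\rm rt}_{1,m})\to K(P_m)$ is a quasi-isomorphism.
\item Multiplication by $2$ on $\mathscr E$ acts diagonalizably on $\KH_\bullet(P_m)$. The eigenspace of $2^{10}$ is $\bigwedge^{10}L_m\otimes R_\bullet$, naturally in the lattice, for a graded object $R_\bullet$ independent of $m$.
\item We have $R_a=0$ for $a>11$, and $R_{11}\ne0$.
\end{enumerate}
\end{lm}
\begin{proof}
The complement of $M^{\rm rt}_{1,m}$ is stratified by finite quotients of products of spaces $M_{0,j}$. These products are complements of affine hyperplane arrangements, so their Kato homology is small by (K1) and (K2). After adding a level structure, the map $M^{\rm rt}_{1,m}\to P_m$ is a sequence of blow-ups along smooth centres. This proves (1).

Over a modular curve with level structure, the relative Chow motive of $\mathscr E\otimes L_m$ is $\bigoplus_j\Sym^j(h_1\otimes L_m)$, where $h_1=h_1(\mathscr E)$. Multiplication by $2$ acts as $2^j$ on the $j$-th summand, and $\Sym^2h_1$ is the Lefschetz motive \cite{DM,Kun}. By (K2) and (K3), Kato homology is a functor on effective relative motives that kills multiples of the Lefschetz motive. In the Cauchy decomposition of $\Sym^j(h_1\otimes L_m)$, every term other than $\bigwedge^jh_1\otimes\bigwedge^jL_m$ is a summand of such a multiple. Taking invariants under the group of the level structure gives (2), with $R_\bullet$ the invariant part of $\KH_\bullet(\bigwedge^{10}h_1)$.

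The contribution of $\bigwedge^jh_1$ is a summand of $\KH_\bullet(P_{j+1})$, so it vanishes in degrees above $j+1$. Hence $R_a=0$ for $a>11$, and $R_{11}=\KH_{11}(P_{11})$. The latter group contains $\Inv^{11}(X,\QZ)$, so (3) follows from Proposition \ref{prop:heegner}.
\end{proof}

Consider the analogue of Deligne's weight complex,
\[T=\bigoplus_\Gamma\big(K(\Mb_\Gamma)\otimes\det E(\Gamma)\big)_{\Aut\Gamma}.\]
The sum runs over isomorphism classes of stable graphs, and $E(\Gamma)$ is the set of edges. The term $K_a(\Mb_\Gamma)$ is placed in degree $a+|E(\Gamma)|$. The differential combines the Kato differential with the alternating sum of the pushforwards given by contracting an edge.

The complex $T$ vanishes above degree $N$. Its term of degree $N$ has one component $c_\Gamma$ at the generic point of each $\Mb_\Gamma$. The cycle condition says two things:
\begin{itemize}
\item each $c_\Gamma$ is unramified on $M_\Gamma$;
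\item its residue along a boundary divisor $D$ is a non-zero rational multiple of $c_{\Gamma_D}$.
\end{itemize}
Consequently, if $\rH_N(T)$ has non-zero projection to the summand of a graph $\Gamma_0$, then $\KH_{\dim M_\Gamma}(M_\Gamma)\ne0$ for every contraction $\Gamma$ of $\Gamma_0$.

\begin{prop}\label{prop:lift}
Assume that $3g+2n\le30$. Let $w$ be as in \S\ref{sub:trivalent} with $p=11$, and let $\Gamma_0$ be a graph with $w(\Gamma_0)\ne0$. Then $\rH_N(T)$ has non-zero projection to the summand of $\Gamma_0$.
\end{prop}
\begin{proof}
The positive integers $2g(v)-2+n(v)$ add up to $2g-2+n\le18$. Call a vertex \emph{heavy} if this integer is at least $11$. A graph has at most one heavy vertex. If it has one, the integer is at most $7$ for all the other vertices, so their moduli spaces are unirational.

Let $T^{\ge h}\subset T$ be spanned by the graphs with a heavy vertex of genus at least $h$. This condition is preserved by contractions, so $T^{\ge h}$ is a subcomplex. By Corollary \ref{cor:inert} and Lemma \ref{lm:constant}, the complex $T^{\ge2}$ is acyclic. It therefore suffices to prove the statement for $T^1=T^{\ge1}/T^{\ge2}$.

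A graph in $T^1$ has a heavy vertex of genus one and valence $m\ge11$, which we take as the root. It has at most $N-11$ edges. The other factors of $\Mb_\Gamma$ are unirational, so the projection $\Mb_\Gamma\to\Mb_{1,m}$ is an isomorphism on Kato homology, by \cite{BS} and (K3). By Lemma \ref{lm:genus one}(1), we may then replace each $K(\Mb_\Gamma)$ by $K(P_m)$. This replacement commutes with the differential: contracting an edge between the root and a rational vertex induces a diagonal embedding $P_m\to P_{m'}$, and contracting an edge away from the root induces the identity.

Multiplication by $2$ acts on the resulting complex. Filter the complex by the number of edges. By Lemma \ref{lm:genus one}(2), the part of the spectral sequence with eigenvalue $2^{10}$ is
\[E^1_{r,a}=\mathsf G_r\otimes R_a,\qquad\mathsf G_r=\bigoplus_{|E(\Gamma)|=r}\Big(\QQ\otimes{\textstyle\bigwedge^{10}}L_m\otimes\det E(\Gamma)\Big)_{\Aut\Gamma}.\]

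The symmetric group acts on $\bigwedge^{10}L_{11}$ by the sign. So $w$ defines an element $\sum_\Gamma w(\Gamma)[\Gamma]/|\Aut\Gamma|$ of $\mathsf G_{N-11}$. We claim that it is a cycle. An element of $\bigwedge^{10}L_{12}$ vanishes if it is killed by the twelve projections $L_{12}\to L_{11}$. The $i$-th projection kills the image of the diagonal where $j$ and $k$ coincide, unless $i\in\{j,k\}$. So the required identities are exactly those checked in the proof of Proposition \ref{prop:trivalent}.

Thus $d^1$ vanishes on $w\otimes R_{11}$. For $s\ge2$, the target of $d^s$ is a subquotient of $\mathsf G_{N-11-s}\otimes R_{10+s}$, which is zero by Lemma \ref{lm:genus one}(3). Hence $w\otimes R_{11}$ lies in the image of $\rH_N(T^1)$. Its projection to $\Gamma_0$ is non-zero, because $R_{11}\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
Apply Proposition \ref{prop:lift} in two cases. For $(g,n)=(7,2)$ take three tripods. For $(g,n)=(10,0)$ take three tripods and a block of type $(2,2)$.

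Contract all the edges of $\Gamma_0$ except those of $j$ tripods. The resulting graph has $M_\Gamma=M_{g-2j,\,n+3j}$. If $j\le2$ and we also keep one edge of another tripod, we get $M_\Gamma=M_{g-2j-1,\,n+3j+2}$. Every pair in the statement arises in this way. So for each of these pairs the group $\KH_{3g-3+n}(M_{g,n})$ is not small.

This group injects into $\Inv^{3g-3+n}(\sM_{g,n},\QZ)$, because the generic stabilizer is trivial. By a transfer argument, the kernel of the pullback to $\sM_{g,n'}$ has bounded exponent. Hence $\Inv^{3g-3+n}(\sM_{g,n'},\QZ)$ is not small. Its $\ell$-torsion is therefore infinite, and we conclude by \eqref{eq:BK}.
\end{proof}

\begin{rmk}\label{rmk:limit}
For larger genus the obstructions to lifting lie in the Kato homology of spaces $\Mb_{h,m}$ that are not unirational, and we cannot control these groups. For the four pairs excluded in Theorem B, the classes of Section \ref{sec:cusp} do not have top degree, so the argument with Kato homology does not apply to them.
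\end{rmk}

\end{document}
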